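# Cantor's uniqueness theorem in several variables: false for cubes, true for curved bodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge2$ we construct a nonzero trigonometric series in $d$ variables whose cubic partial sums converge to zero at every point. This settles the uniqueness problem for square and cubic convergence, with the answer conjectured by Ash. The same series converges to zero restrictedly rectangularly. In the opposite direction, we prove uniqueness for square convergent double series with bounded coefficients. We also prove uniqueness, with no condition on the coefficients, for summation over the dilates of any positively curved convex body. For the ball this gives a short proof of Bourgain's theorem.

## 1. Introduction

Cantor proved in 1870 that a trigonometric series which converges to zero everywhere has all its coefficients equal to zero. For a series

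$$\sum_{n\in\mathbb Z^d}c_ne^{in\cdot x},\qquad x\in\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d, \tag{1}$$

the corresponding question depends on the order of summation. Throughout, $|\xi|=\max_i|\xi_i|$ for $\xi\in\mathbb R^d$.

The rectangular partial sums of (1) are taken over $|n_1|\le N_1,\dots,|n_d|\le N_d$. The series converges

- *unrestrictedly rectangularly* if these sums converge as $\min N_i\to\infty$;
- *restrictedly rectangularly* if, for every fixed $\lambda\ge1$, they converge as $\min N_i\to\infty$ subject to $\max N_i\le\lambda\min N_i$;
- *over cubes* (over squares, if $d=2$) if they converge as $N_1=\dots=N_d\to\infty$.

Each mode implies the next. For a compact convex set $\Omega\subset\mathbb R^d$ with $0$ in its interior, which we call a *convex body*, we also put

$$S_R^\Omega(x)=\sum_{n\in R\Omega}c_ne^{in\cdot x}.$$

The Euclidean ball gives *spherical* convergence.

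### Previous results

Uniqueness holds for unrestricted rectangular convergence. This is due to Ash and Welland [5] for $d=2$, and to Tetunashvili [15] and Ash, Freiling and Rinne [1] for all $d$.

Uniqueness also holds for spherical convergence. For $d=2$ this follows from work of Shapiro [14] and Cooke [9]. For all $d$ it was proved by Bourgain [7], using a theorem of Connes [8]. Ash and Wang [3] extended it to series converging everywhere to a finite integrable function. These proofs rest on the potential theory of the Laplacian.

For cubic convergence the problem has remained open in every dimension $d\ge2$, and Ash conjectured that uniqueness fails. See the survey [4] and, for the status in 2026, the introduction of [12]. Ash and Wang [2] showed that an everywhere square convergent, or restrictedly rectangularly convergent, series can have coefficients of any subexponential growth.

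In one variable, Kozma and Olevskiĭ [13] constructed a nonzero series with $c_n\to0$ whose partial sums tend to zero everywhere along a subsequence. They also showed that such a subsequence must have very long gaps.

### New results

**Theorem 1.** *Let $d\ge2$. There is a series (1) with $c_0=1$ which converges to zero restrictedly rectangularly, and in particular over cubes, at every point of $\mathbb T^d$. More generally, any finitely many coefficients of such a series can be prescribed arbitrarily.*

Call a convex body $\Omega$ *strongly convex* if there is $\kappa>0$ such that for every $\xi\in\partial\Omega$ some linear form $l$ satisfies

$$l(\xi)=1,\qquad l(\zeta)\le1-\kappa|\zeta-\xi|^2\quad\text{for all }\zeta\in\partial\Omega. \tag{2}$$

Every convex body with $C^2$ boundary of positive Gaussian curvature is strongly convex.

**Theorem 2.** *Let $\Omega\subset\mathbb R^d$ be a convex body. Suppose that $\sup_R|S_R^\Omega(x)|<\infty$ for every $x$, and that $S^\Omega_R\to f$ almost everywhere, where $f\in L^2(\mathbb T^d)$. Assume one of the following:*

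*(a) $\sum_{|n|\le R}|c_n|^2=O(R^2)$;*

*(b) $\Omega$ is strongly convex;*

*(c) $d=2$ and $\partial\Omega$ contains no segment parallel to a nonzero integer vector.*

*Then $c_n=\hat f(n)$ for all $n$. In particular, if $S_R^\Omega\to0$ everywhere, then all $c_n$ vanish.*

Bourgain's theorem is case (b) with $\Omega$ the ball and $f=0$. We do not recover the extension to $f\in L^1$ which is proved for the ball in [3].

**Corollary 3.**

*(i) A double series with bounded coefficients which converges to zero everywhere over squares is identically zero. This is false without boundedness.*

*(ii) Cantor's theorem holds for summation over the $\ell^p$ balls of $\mathbb R^2$, $1\le p\le\infty$, if and only if $1<p<\infty$.*

*Proof.* Everything follows at once from the two theorems, except the case $p=1$. For that case substitute $(x+y,x-y)$ into the double series of Theorem 1 and use $|j+k|+|j-k|=2\max(|j|,|k|)$. ∎

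Both proofs start from ideas in [13]. The construction there makes a partial sum small on the support of all later approximations. The uniqueness arguments there pair a partial sum with the series, on a portion of the support given by Baire's theorem. Other debts are noted where they occur. The proofs below are self-contained.

## 2. The counterexample

For a formal series $f=\sum\hat f(n)e^{inx}$ in one variable, write

$$S_Xf=\sum_{|n|\le X}\hat f(n)e^{inx},\qquad H(f,X)=\sum_{|n|\le X}|\hat f(n)|,\qquad \tau(f,X)=\sum_{|n|>X}|\hat f(n)|,$$

and $\|f\|_A=\sum|\hat f(n)|$. Smooth means $C^\infty$, and smooth functions are identified with their Fourier series. Let $E^\delta$ be the closed $\delta$-neighbourhood of $E\subset\mathbb T$. For a positive integer $R$ let $L_R=(2\pi/R)\mathbb Z\subset\mathbb T$.

Our series is a product of two series in one variable.

**Proposition 4.** *Let $P,Q$ be trigonometric polynomials, $X_0\ge1$ and $0<\varepsilon\le1$. There are formal series $u,v$ with $H(u-P,X_0)\le\varepsilon$ and $H(v-Q,X_0)\le\varepsilon$ such that, for all $x,y\in\mathbb T$ and all $\lambda\ge1$,*

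$$S_{N_1}u(x)\,S_{N_2}v(y)\to0\qquad\text{as }N_1,N_2\to\infty,\quad \lambda^{-1}\le N_1/N_2\le\lambda .$$

*Proof of Theorem 1, given Proposition 4.* The series which converge restrictedly rectangularly to zero everywhere form a vector space. Their arrays $(c_n)_{|n|\le X_0}$ therefore form a subspace $E$ of a finite-dimensional space. In particular $E$ is closed.

Given $|k|\le X_0$, apply the proposition to $P=e^{ik_1x}$ and $Q=e^{ik_2x}$. The array of
$$u(x_1)v(x_2)e^{i(k_3x_3+\dots+k_dx_d)}$$
belongs to $E$, and it tends to the $k$-th unit vector as $\varepsilon\to0$. Hence $E$ is the whole space. ∎

The idea of the proposition is that the two factors take turns. In the $j$-th range of frequencies one factor is at rest: its partial sums are very close to a fixed smooth function $b_j$, which vanishes on a lattice. Meanwhile the other factor moves its support into a tiny neighbourhood of the lattice on which $b_{j-1}$ vanishes. The move creates very large coefficients. If that lattice is fine enough, the Fourier tail of $b_j$ can be made small enough to compensate for them.

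### 2.1. Three operations

**Averaging.** For smooth $f$, $\ell>0$ and an integer $q\ge1$, let $B_{\ell,q}f$ be the result of applying $q$ times the moving average over $[x-\ell/q,x+\ell/q]$. This is the familiar device behind Ehrenpreis cutoff functions. Its Fourier multiplier is $\big(\frac{\sin(n\ell/q)}{n\ell/q}\big)^q$. Therefore

$$\operatorname{supp}B_{\ell,q}f\subset(\operatorname{supp}f)^\ell,\qquad |\widehat{B_{\ell,q}f}(n)|\le\frac{|\hat f(n)|}{\max\{1,(\ell|n|/q)^q\}}. \tag{3}$$

For fixed $n$ and $\ell$ the multiplier tends to $1$ as $q\to\infty$. By dominated convergence, $\|B_{\ell,q}f-f\|_A\to0$.

**Creating zeros.** Let $f,g$ be smooth with $|\hat g|\le|\hat f|$, and put $b=(1-\cos Rx)g$. Then $b=0$ on $L_R$ and $\|b\|_A\le2\|f\|_A$. Moreover,

$$H(b-g,X)\le\tau(f,R/2)\qquad(X<R/2), \tag{4}$$

$$H(b,X)\le2H(f,3X)+\tau(f,R/2)\qquad(X\ge0), \tag{5}$$

$$\tau(b,X)\le2\tau(g,X/2)\qquad(X\ge2R). \tag{6}$$

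These follow from $\hat b(n)=\hat g(n)-\frac12\hat g(n-R)-\frac12\hat g(n+R)$. For (5), use (4) if $X<R/2$, and use $X+R\le3X$ otherwise.

**Moving onto a lattice.** For $\rho>0$ fix a smooth $\psi_\rho\ge0$ on $\mathbb T$, supported in $\{0\}^\rho$, with $\hat\psi_\rho(0)=1$. Thus $|\hat\psi_\rho|\le1$, and $\hat\psi_\rho(n)\to1$ as $\rho\to0$. Let $p(x)$ be a nearest point of $(2\pi/R)\mathbb Z$ to $x\in\mathbb R$. For smooth $b$ define the smooth function

$$W_{R,q,\rho}b(y)=\frac1{2\pi}\int_0^{2\pi}b(x)\sum_{k<q}\frac{(p(x)-x)^k}{k!}\,\psi_\rho^{(k)}(y-p(x))\,dx .$$

Since $|p(x)-x|\le\pi/R$,

$$\operatorname{supp}W_{R,q,\rho}b\subset(L_R)^\rho\cap(\operatorname{supp}b)^{\pi/R+\rho}. \tag{7}$$

The $n$-th Fourier coefficient of this function is

$$\hat\psi_\rho(n)\cdot\frac1{2\pi}\int_0^{2\pi}b(x)e^{-inp(x)}\sum_{k<q}\frac{(in(p(x)-x))^k}{k!}\,dx .$$

For all real $t$ we have $|e^{it}-\sum_{k<q}(it)^k/k!|\le|t|^q/q!\le(e|t|/q)^q$. As $e\pi<9$, it follows that for all $n$

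$$\widehat{W_{R,q,\rho}b}(n)=\hat\psi_\rho(n)\big(\hat b(n)+\gamma(n)\big),\qquad|\gamma(n)|\le\|b\|_A\Big(\frac{9|n|}{Rq}\Big)^q . \tag{8}$$

We shall use the same $q$ in (3) and (8). When $R\ell$ is large, the decay in (3) then cancels the growth in (8), *uniformly in $q$*.

### 2.2. The induction

At the start of step $j\ge1$ we have smooth functions $b_{j-1},f_j$, a positive integer $R_{j-1}$, and positive numbers $\ell_j,M_j,X_{j-1}$ such that

$$b_{j-1}=0\text{ on }L_{R_{j-1}},\qquad R_{j-1}\ell_j\ge60j,\qquad M_j\ge\max\{1,\|b_{j-1}\|_A,2\|f_j\|_A\}. \tag{9}$$

To begin, take $f_1=P$, $\ell_1=1$, $R_0>\max\{60,X_0+\deg Q\}$, $b_0=(1-\cos R_0x)Q$, and $M_1$ large enough. Note that $H(b_0-Q,X_0)=0$.

In step $j$ put $\delta_j=\varepsilon2^{-j}/M_j$ and make the following choices, in this order.

1. Choose $0<\ell_{j+1}\le\ell_j/2$ so small that
$$M_j|b_{j-1}|\le1/j\quad\text{on }(L_{R_{j-1}})^{3\ell_{j+1}}. \tag{10}$$

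2. Choose an integer $R_j>2X_{j-1}$ with $R_j\ell_{j+1}\ge60(j+1)$ and $\tau(f_j,R_j/2)\le\delta_j/2$.

3. Choose an integer $T_j\ge2R_j$ such that
$$58\,jNM_j\,\tau(f_j,N/2)\le1/j\quad\text{for all }N\ge T_j. \tag{11}$$
This is possible because $f_j$ is smooth. Put $X_j=jT_j$.

4. Choose $q_j$ so large that
$$\|B_{\ell_j,q_j}f_j-f_j\|_A\le\frac{\delta_j}2,\qquad(2X_j+1)M_j\Big(\frac{9X_j}{R_{j-1}q_j}\Big)^{q_j}\le\frac{\delta_j}2 .$$
Put $b_j=(1-\cos R_jx)\,B_{\ell_j,q_j}f_j$. Then $\|b_j\|_A\le M_j$, and by (4),
$$H(b_j-f_j,X_{j-1})\le\delta_j. \tag{12}$$

5. Put $f_{j+1}=W_{R_{j-1},q_j,\rho_j}b_{j-1}$, where $0<\rho_j\le\ell_{j+1}$ is so small that
$$H(f_{j+1}-b_{j-1},X_j)\le\delta_j. \tag{13}$$
This is possible by (8) and the choice of $q_j$. Put $M_{j+1}=\max\{M_j,2\|f_{j+1}\|_A\}$.

Now (9) holds for $j+1$, and the induction continues. The sequences $T_j$ and $X_j$ increase to infinity, and $M_j$ is nondecreasing.

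Apply (13) and (12) alternately along the chain $b_j,f_{j+2},b_{j+2},f_{j+4},\dots$. This shows that $b_1,b_3,\dots$ converge coefficientwise to a formal series $u$, and that $b_0,b_2,\dots$ converge coefficientwise to a formal series $v$. Write $u_j=u$ for odd $j$ and $u_j=v$ for even $j$. The same chain gives

$$H(u_j-b_j,X_{j+1})\le\sum_{i>j}\delta_i\le\frac{\varepsilon2^{-j}}{M_{j+1}}\qquad(j\ge0). \tag{14}$$

The case $j=0$ gives $H(v-Q,X_0)\le\varepsilon$. The case $j=1$, together with (12), gives $H(u-P,X_0)\le\varepsilon$.

### 2.3. Convergence

**Lemma 5.** *For every $x\in\mathbb T$, $M_{j+1}b_j(x)\to0$ as $j\to\infty$.*

*Proof.* For $j\geq1$ put $K_j=(\operatorname{supp}f_j)^{2\ell_j}$. By (3), $\operatorname{supp}b_j\subset(\operatorname{supp}f_j)^{\ell_j}\subset K_j$. By (7),

$$K_{j+2}\subset(L_{R_j})^{3\ell_{j+2}}\cap(\operatorname{supp}f_j)^{\ell_j+\pi/R_j+3\ell_{j+2}} .$$

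Since $\pi/R_j\le\ell_j/4$ and $\ell_{j+2}\le\ell_j/4$, we get $K_{j+2}\subset K_j$. By (10) we also get $M_{j+1}|b_j|\le1/(j+1)$ on $K_{j+2}$.

Fix $x$ and a parity of $j$. If $x\in K_j$ for all $j$ of that parity, the last bound applies to all of them. Otherwise $x\notin K_j$, and hence $b_j(x)=0$, for all large $j$ of that parity. ∎

**Lemma 6.** *If $j\geq 1$ and $N\ge T_j$, then $\tau(b_j,N)\,H(b_{j+1},jN)\le1/j$.*

*Proof.* Put $Z=\max\{1,(\ell_jN/(2q_j))^{q_j}\}$. By (6) and (3),

$$\tau(b_j,N)\le2\tau(f_j,N/2)/Z .$$

If $|n|\le3jN$, then (9) gives $9|n|/R_{j-1}\le\ell_jN/2$. So (8) gives $|\hat f_{j+1}(n)|\le2M_jZ$ for these $n$, and there are at most $7jN$ of them. We also have $\tau(f_{j+1},R_{j+1}/2)\le1$. Hence (5) yields

$$H(b_{j+1},jN)\le28\,jNM_jZ+1\le29\,jNM_jZ .$$

Multiply the two estimates and use (11). ∎

*Proof of Proposition 4.* Let $T_j\le N<T_{j+1}$, let $N',N''\in[N,jN]$, and let $s,t\in\mathbb T$. By Lemma 6,

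$$|S_{N'}b_j(s)\,S_{N''}b_{j+1}(t)|\le\big(|b_j(s)|+\tau(b_j,N)\big)H(b_{j+1},jN)\le M_{j+1}|b_j(s)|+\frac1j .$$

Each factor on the left has modulus at most $M_{j+1}$. Since $jN\le X_{j+1}$, (14) shows that replacing $b_j,b_{j+1}$ by $u_j,u_{j+1}$ changes each factor by at most $2^{-j}/M_{j+1}$. Thus

$$|S_{N'}u_j(s)\,S_{N''}u_{j+1}(t)|\le M_{j+1}|b_j(s)|+\frac1j+3\cdot2^{-j}.$$

Now let $N_1,N_2$ be as in the proposition. Put $N=\min(N_1,N_2)$ and define $j$ by $T_j\le N<T_{j+1}$. Then $j\to\infty$. Once $j\ge\lambda$, both $N_1$ and $N_2$ lie in $[N,jN]$. For either parity of $j$ we obtain

$$|S_{N_1}u(x)\,S_{N_2}v(y)|\le M_{j+1}\big(|b_j(x)|+|b_j(y)|\big)+\frac1j+3\cdot2^{-j}.$$

This tends to zero by Lemma 5. ∎

## 3. Uniqueness under the growth condition

Integrals on $\mathbb T^d$ are taken with respect to normalized measure, and $\|\cdot\|$ is the $L^2$ norm. Put

$$\|F\|_{[s]}=\Big(\sum_{s<|n|\le2s}|\hat F(n)|^2\Big)^{1/2}.$$

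A smooth function which is bounded on the support of a distribution can be truncated without changing its pairing with that distribution. The next lemma says that truncation preserves $3/2$ derivatives, whereas condition (a) costs only one. The role of the exponent $3/2$ for composition operators is well known; see Bourdaud and Meyer [6].

**Lemma 7.** *Let $g$ be smooth on $\mathbb T^d$ and let $M>0$. There is a smooth $F$ with $|F|\le4M$, with $F=g$ wherever $|g|\le M$, and with*

$$\|F\|_{[s]}^2\le40\,s^{-3}\sum_{i=1}^d\|\partial_ig\|\,\|\partial_i^2g\|\qquad\text{for all }s>0.$$

*Proof.* By treating real and imaginary parts separately, it suffices to prove this for real $g$, with $2M$ and $10$ in place of $4M$ and $40$.

Let $\theta$ be smooth and even, nonincreasing on $[0,\infty)$, equal to $1$ on $[-M,M]$ and to $0$ outside $[-2M,2M]$. Put
$$F(x)=\int_0^{g(x)}\theta(t)\,dt .$$
Only the last assertion needs proof.

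Fix $i$ and let primes on functions on $\mathbb T^d$ denote $\partial_i$. The function $z=F'|F'|=\theta(g)^2g'|g'|$ is $C^1$, and

$$z'=(\theta^2)'(g)\,|g'|^3+2\theta(g)^2|g'|g''.$$

The function $\Theta(t)=\int_0^t|(\theta^2)'|$ satisfies $|\Theta|\le1$. Integration by parts gives

$$\int|(\theta^2)'(g)|\,|g'|^3=\int(\Theta(g))'\,g'|g'|=-2\int\Theta(g)|g'|g''\le2\|g'\|\|g''\|.$$

So $\int|z'|\le4\|g'\|\|g''\|$.

For real $a,b$ we have $|a-b|^2\le2\big|a|a|-b|b|\big|$. Hence, with $e_i$ the $i$-th unit vector,

$$\|F'(\cdot+e_i/s)-F'\|^2\le\frac2s\int|z'|\le\frac8s\|g'\|\|g''\|.$$

By Parseval's identity the left side is at least

$$4\sin^2(1/2)\,s^2\sum_{s<|n_i|\le2s}|\hat F(n)|^2 .$$

Since $4\sin^2(1/2)>0.9$, summing over $i$ proves the lemma. ∎

*Proof of Theorem 2(a).* By (a), the series (1) defines a distribution $U$. Suppose that $K=\operatorname{supp}(U-f)$ is nonempty. Below, $r$ and $s$ are positive integers. The constants $C$ do not depend on them, nor on the parameter $L$ of Step 3.

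**Step 1: localization.** The closed sets $\{x\in K:\sup_R|S^\Omega_R(x)|\le M\}$, $M\in\mathbb N$, cover $K$. By Baire's theorem there are $M$ and an open set $O$ meeting $K$ such that $|S_R^\Omega|\le M$ on $K\cap O$ for all $R$.

Choose a smooth $\varphi$ supported in $O$, with $0\le\varphi\le1$ and $\varphi=1$ near some point of $K$. Then
$$V=\varphi\,(U-f)$$
is a nonzero distribution supported in $K\cap O$. By (a) and Minkowski's inequality,

$$A(s):=\Big(\sum_{|n|\le s}|\hat V(n)|^2\Big)^{1/2}\le C\sum_k|\hat\varphi(k)|(s+|k|)\le Cs. \tag{15}$$

**Step 2: averaging the partial sums.** After dilating $\Omega$ we may assume $[-1,1]^d\subset\Omega$. Let $\nu(\xi)=\min\{R\geq0:\xi\in R\Omega\}$. This is a Lipschitz function. Let $\sigma_r$ be the Fourier multiplier operator with symbol

$$m_r(n)=\min\{1,(2-\nu(n)/r)_+\}.$$

Then $0\le m_r\le1$ and $m_r(n)=1$ for $|n|\le r$. Also $m_r(n)=0$ for $|n|>C_0r$, with a fixed integer $C_0$, and $|m_r(n+k)-m_r(n)|\le C|k|/r$. Put

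$$g_r=\varphi\,\sigma_rU=\frac{\varphi}{r}\int_r^{2r}S_R^\Omega\,dR .$$

This function is smooth, and $|g_r|\le M$ on $\operatorname{supp}V$. We claim that

$$g_r=\sigma_rV+E_r,\qquad\|\partial_i^aE_r\|\le Cr^a\quad(a=0,1,2). \tag{16}$$

Indeed,

$$E_r=\sigma_r(\varphi f)+\sum_k\hat\varphi(k)\sum_n\big(m_r(n)-m_r(n+k)\big)c_ne^{i(n+k)\cdot x}.$$

The first term satisfies the bounds because $f\in L^2$. In the inner sum, the nonzero terms have $|n|,|n+k|\le C_0r+|k|$. By (a), the inner sum has norm at most
$$C\frac{|k|}r(r+|k|)\le C(1+|k|)^2 .$$
Its derivatives of order $a$ therefore have norm at most $Cr^a(1+|k|)^{2+a}$. Since $\hat\varphi$ decays rapidly, (16) follows.

**Step 3: $A$ is bounded.** Suppose instead that $A(s)\to\infty$. By (15), $A(s)s^{-5/4}\to0$, so this sequence attains its maximum on each set $\{s\ge s_0\}$. Hence there are arbitrarily large $r$ such that

$$A(s)\le(s/r)^{5/4}A(r)\qquad\text{for all }s\ge r. \tag{17}$$

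Take such an $r$ with $A(r)\ge1$. By (16) and (17),
$$\|\partial_i^ag_r\|\le Cr^aA(r)\qquad(a=0,1,2).$$
Apply Lemma 7 to $g_r$ at level $M+1$. We get a smooth $F$ which equals $g_r$ on a neighbourhood of $\operatorname{supp}V$ and satisfies

$$\|F\|\le C,\qquad\|F\|_{[s]}\le C(r/s)^{3/2}A(r). \tag{18}$$

For smooth $h$ write $\langle h,V\rangle=\sum\hat h(n)\overline{\hat V(n)}$. This vanishes if $h=0$ near $\operatorname{supp}V$. Therefore

$$A(r)^2\le\langle\sigma_rV,V\rangle=\langle F,V\rangle-\langle E_r,V\rangle. \tag{19}$$

For any integer $L\ge1$, the Cauchy–Schwarz inequality on dyadic blocks and (17) give

$$|\langle h,V\rangle|\le A(r)\Big(L^{5/4}\|h\|+\sum_{j\ge0}(2^{j+1}L)^{5/4}\|h\|_{[2^jLr]}\Big). \tag{20}$$

By (16), $\|E_r\|\le C$ and $\|E_r\|_{[s]}\le C(r/s)^2$. So (20) with $L=1$ gives $|\langle E_r,V\rangle|\le CA(r)$. By (18) and (20),

$$|\langle F,V\rangle|\le CL^{5/4}A(r)+CL^{-1/4}A(r)^2 .$$

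Fix $L$ so that $CL^{-1/4}\le1/2$ here. Then (19) bounds $A(r)$ by a constant independent of $r$. This contradicts $A(s)\to\infty$.

**Step 4: conclusion.** By Step 3 and (16), the functions $g_r$ are bounded in $L^2$. They converge almost everywhere to $\varphi f$, and so they converge to $\varphi f$ in $L^1$. They also converge to $\varphi U$ as distributions. Hence $V=0$, a contradiction. So $K$ is empty and $U=f$. ∎

## 4. Curvature implies the growth condition

A finite set is in *convex position* if each of its points is a vertex of its convex hull. Equivalently, each of its points is the unique maximizer on the set of some linear form.

**Lemma 8.** *For every nonempty open $O\subset\mathbb T^d$ there is $C_O$ such that, for every finite $\Lambda\subset\mathbb Z^d$ in convex position and all complex numbers $a_n$,*

$$\sum_{n\in\Lambda}|a_n|^2\le C_O\int_O\Big|\sum_{n\in\Lambda}a_ne^{in\cdot x}\Big|^2dx .$$

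Hare [10] proved such an inequality for any fixed set which contains no parallelepipeds of large dimension. The union argument below goes back to Kahane [11]. We include a proof because we need a constant independent of $\Lambda$.

*Proof.* Call a finite set $\Lambda\subset\mathbb Z^d$ *$(\varepsilon,C)$-removable* if for every $p\in\mathbb Z^d$ there is a complex measure $\mu$, supported in $[-\varepsilon,\varepsilon]^d$ and of total variation at most $C$, such that

$$\hat\mu(p)=1,\qquad\hat\mu=0\text{ on }\Lambda\setminus\{p\}.$$

Here $\hat\mu(n)=\int e^{-in\cdot x}d\mu$. By convolution, the union of an $(\varepsilon_1,C_1)$-removable set and an $(\varepsilon_2,C_2)$-removable set is $(\varepsilon_1+\varepsilon_2,C_1C_2)$-removable. Let $0<\varepsilon\le1$.

*Single points.* Every set $\{n\}$ is $(\varepsilon,1/\sin(\varepsilon/2))$-removable. If $p=n$, take $\mu=\delta_0$. Otherwise choose a coordinate $j$ with $p_j\ne n_j$, put $t=\varepsilon e_j/|p_j-n_j|$, and take

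$$\mu=\frac{\delta_t-e^{-in\cdot t}\delta_0}{e^{-ip\cdot t}-e^{-in\cdot t}} .$$

*Separated sets.* Fix a smooth $\psi\ge0$ supported in $[-\varepsilon,\varepsilon]^d$ with $\hat\psi(0)=1$. Fix an integer $D=D(\varepsilon)\geq1$ with $\sum_{|n|\ge D}|\hat\psi(n)|\le1/2$. Suppose that distinct points of $\Lambda$ are at distance at least $2D$. Given $p$, put

$$\Gamma=\{p\}\cup\{n\in\Lambda:|n-p|\ge D\}.$$

The matrix $(\hat\psi(n-n'))_{n,n'\in\Gamma}$ is within $1/2$ of the identity as an operator on $\ell^1(\Gamma)$. So there are numbers $\alpha_n$ with $\sum|\alpha_n|\le2$ such that $\psi\sum_\Gamma\alpha_ne^{in\cdot x}$ has Fourier coefficient $1$ at $p$ and $0$ on $\Gamma\setminus\{p\}$. This function has $L^1$ norm at most $2$.

At most one point of $\Lambda$ lies outside $\Gamma$, and we remove it by convolving with the measure for a single point. Thus $\Lambda$ is $(2\varepsilon,2/\sin(\varepsilon/2))$-removable.

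*Sets without parallelepipeds.* A *$k$-parallelepiped* is a family of points $n+\sum_{i\in I}h_i$, $I\subset\{1,\dots,k\}$, where the $h_i$ are nonzero but not necessarily distinct. We claim that for all $k$ and $\varepsilon$ there is $C(k,\varepsilon)$ such that every finite set containing no $k$-parallelepiped is $(\varepsilon,C(k,\varepsilon))$-removable.

For $k=0$ the set is empty, and $\mu=\delta_0$ works. Let $k\ge1$ and let $\Lambda$ contain no $k$-parallelepiped. For $h\ne0$ the set $\Lambda_h=\Lambda\cap(\Lambda-h)$ contains no $(k-1)$-parallelepiped.

Let $J$ be the number of integer vectors with $0<|h|<2D$. Then $\Lambda$ is the union of these $J$ sets $\Lambda_h$ and a $2D$-separated set. Apply the induction hypothesis to each $\Lambda_h$ with $\varepsilon/J$. It follows that $\Lambda$ is $(3\varepsilon,C)$-removable, with $C$ depending only on $d,k,\varepsilon$. Since $\varepsilon$ is arbitrary, the claim follows.

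*Sets in convex position.* Such a set $\Lambda$ contains no $(d+1)$-parallelepiped. Suppose it did, and take a nontrivial real relation $\sum t_ih_i=0$. Put $I=\{i:t_i>0\}$ and $p=n+\sum_{i\in I}h_i$. Let $l$ be a linear form whose unique maximizer on $\Lambda$ is $p$. Then $l(h_i)>0$ for $i\in I$ and $l(h_i)<0$ for $i\notin I$. So $\sum t_il(h_i)>0$, which is absurd.

*The inequality.* A translation of $O$ only changes the phases of the $a_n$, so we may assume $[-2\varepsilon,2\varepsilon]^d\subset O$. We have shown that $\Lambda$ is $(\varepsilon,C)$-removable with $C=C(d+1,\varepsilon)$. Let $\mu_p$ be the corresponding measures, and put

$$w=\sum_{p\in\Lambda}a_p\;\mu_p*(\psi e^{ip\cdot x}).$$

Then $w$ is supported in $O$, and $\hat w(n)=a_n$ for $n\in\Lambda$. Moreover $|\hat w(n)|\le C\sum_p|a_p||\hat\psi(n-p)|$ for all $n$, so $\|w\|\le C\|\hat\psi\|_{\ell^1}\|a\|_{\ell^2}$. Finally,

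$$\sum_\Lambda|a_n|^2=\int_O\Big(\sum_\Lambda a_ne^{in\cdot x}\Big)\overline w\,dx,$$

and the Cauchy–Schwarz inequality completes the proof. ∎

*Proof of Theorem 2(b) and (c).* We show that (a) holds. Let $\nu$ be the gauge of $\Omega$, as in Section 3. By Baire's theorem on $\mathbb T^d$, the sums $S_R^\Omega$ are uniformly bounded on some nonempty open set. Apply Lemma 8 to $S_R^\Omega-S_{R'}^\Omega$. It gives a constant $C$ such that

$$\sum_{n\in\Lambda}|c_n|^2\le C\quad\text{whenever }\Lambda=\{n\in\mathbb Z^d:R'<\nu(n)\le R\}\text{ is in convex position}. \tag{21}$$

*Case (b).* Put $\eta=\kappa/4$ and

$$\Lambda_k=\{n\in\mathbb Z^d:(k-1)\eta<\nu(n)^2\le k\eta\}.$$

We show that $\Lambda_k$ is in convex position for all large $k$. Let $n\in\Lambda_k$, $\rho=\nu(n)$ and $\xi=n/\rho$, and let $l$ be the form given by (2). For any other point $n'\in\Lambda_k$ put $\rho'=\nu(n')$ and $\zeta=n'/\rho'$. Then $|\rho'-\rho|<\eta/\rho'$. So for large $k$,

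$$\rho'|\zeta-\xi|=|n'-n-(\rho'-\rho)\xi|\ge1/2 .$$

By (2),

$$l(n')=\rho'\,l(\zeta)\le\rho'-\frac{\kappa}{4\rho'}<\rho=l(n),$$

as required. The set $\{0<|n|\le R\}$ is covered by $O(R^2)$ of the sets $\Lambda_k$, so (21) gives (a).

*Case (c).* For $R>0$ the set $\Lambda=\{n\in\mathbb Z^2:\nu(n)=R\}$ is in convex position. Otherwise some $p\in\Lambda$ would be a convex combination, with positive weights, of other points of $\Lambda$. These points would lie on a supporting line of $R\Omega$ at $p$, so $\partial\Omega$ would contain a segment parallel to a nonzero integer vector.

Taking $R'$ close to $R$ in (21) now shows that the coefficients are bounded. Since $d=2$, this gives (a). ∎

## 5. A remaining question

By Corollary 3, the double series of Theorem 1 necessarily have unbounded coefficients. We do not know whether a nonzero series converging to zero everywhere over cubes can have coefficients of polynomial growth when $d=2$, or bounded coefficients when $d\ge3$.
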